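# Néel order in quasi one-dimensional antiferromagnets down to the Haldane scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Heisenberg chains of large spin $s$, coupled into a square or cubic lattice, have Néel order whenever $J_\perp/J\ge e^{-(2\pi-\epsilon)s}$. On the cubic lattice the order persists up to temperatures of order $s^2\sqrt{JJ_\perp}$. The exponent $2\pi$ is the one predicted for the critical coupling ratio. The $\sigma$-model gap equation gives a cut-off dependent exponent, and the infrared bound alone gives $2\pi/\sqrt6$. The proof works directly with the lattice Hamiltonian and turns the one-loop flow of the $\sigma$-model into an inequality for nonlinear block spins.

## I. INTRODUCTION

Haldane [1] predicted that the antiferromagnetic chain of integer spin $s$ has a gap, of order $e^{-\pi s}$ up to powers of $s$. For $s=1$ a computer-assisted proof of the gap has recently been given [2]. In a crystal the chains are coupled. With $J=1$ and $R=J_\perp/J$, the Hamiltonian is

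$$H=\sum_{\bf r}{\bf S}_{\bf r}\cdot{\bf S}_{{\bf r}+{\bf e}_1}+R\sum_{\bf r}\sum_{i>1}{\bf S}_{\bf r}\cdot{\bf S}_{{\bf r}+{\bf e}_i},\tag{1}$$

and the gap is expected to give way to Néel order at a critical ratio $R_c$.

The mean-field theory of Azzouz and Douçot [3] gives $R_c\sim se^{-2\pi s}$. Sénéchal [4] derived a gap equation for the anisotropic nonlinear $\sigma$-model, and obtained from it a Néel temperature and the ratio

$$R_c=4\exp\left[1-8\pi^2s/3(a\Lambda)^2\right].\tag{2}$$

Here even the exponent depends on the cut-off, which was fitted to $a\Lambda=2.1$. For $s=1$, simulations give $R_c\approx0.044$ on the square lattice and $0.016$ on the cubic lattice [5].

Rigorous results on this problem rest on the infrared bound of Dyson, Lieb and Simon, applied to anisotropic couplings by Kennedy, Lieb and Shastry [6]. At large $s$ it proves order for $R\ge e^{-cs}$ with $c<2\pi/\sqrt6\approx2.57$ (see Sec. IV). We know of no better published bound. Here we reach the predicted exponent.

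We consider infinite-volume limits of Gibbs states on even tori, the chain length being sent to infinity before the cross-section. A ground state means a limit of such states as $T\to0$. The Néel order parameter $m^2$ is the large-box average of the staggered correlation $\pm\langle{\bf S}_{\bf r}\cdot{\bf S}_{{\bf r}'}\rangle$.

**Theorem.** *For every $0<\alpha<1$ there are $\kappa>0$ and $s_0$ with the following property. Let $s\ge s_0$ be an integer or a half-integer, and let $e^{-2\pi\alpha s}\le R\le1$. Then $m^2\ge\kappa s^2$*

*(a) in the ground state, on the square and cubic lattices;*

*(b) on the cubic lattice, for all $T\le\kappa s^2\sqrt R$.*

Thus $R_c\le e^{-(2\pi-o(1))s}$, and $T_N\ge\kappa s^2\sqrt R$ throughout the stated range. We do not prove the matching lower bound on $R_c$.

Section II bounds the fluctuations of nonlinear block spins. It combines a sum rule in time with one in space, in the spirit of Refs. [6,7]. Section III iterates this bound and recovers Polyakov's one-loop flow [8] as an inequality. The cancellation used there is a discrete form of the Bochner formula for harmonic maps [9].

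## II. FLUCTUATIONS OF BLOCK SPINS

This section proves one inequality, which replaces the mapping to the $\sigma$-model. We state it first; the details of its proof are not needed in Sec. III.

Let $s\to\infty$ along a sequence on which $R\to0$. The chains are infinite, and the even periodic cross-section may vary arbitrarily along the sequence. On one chain, with sites $z$, put $\sigma_z={\bf S}_z/s$ and $n_z=(-1)^z\sigma_z$. Spin coherent states turn the Gibbs state into a probability distribution of unit vectors $n_z$, with expectation $\mathbb E$. It is invariant under rotations and even translations. For a polynomial $P$ of bounded degree whose coefficients have bounded absolute sum, $\langle P\rangle=\mathbb EP+O(1/s)$ [10].

Fix an integer $p$ and $\eta>0$. Cut the chain into nested blocks whose lengths $2=L_0<L_1<\dots<L_p$ are powers of two. With $v=2s$ and $\beta=1/T<\infty$, assume

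$$\frac{\ln(L_{j+1}/L_j)}{\pi s}\to\eta,\qquad v\beta\ge100L_p.\tag{3}$$

A *block function* of level 0 is a smooth function on $\mathbb R^3$, evaluated on the even spin of a block of length 2. A block function of level $j+1$ is a smooth function of finitely many averages $\overline X$. Each $X$ has level $j$, and the bar averages it over the sub-blocks of length $L_j$. These smooth functions are kept fixed as $s\to\infty$.

A function of level $j$ depends on $L_j/2$ vectors. We set

$$\Gamma(X)=\frac{L_j}2\sum_i|\nabla_iX|^2.\tag{4}$$

By the chain rule $\Gamma(X)$ is again a block function, and $\Gamma(\overline X)=\overline{\Gamma(X)}$.

**Proposition.** *For every block function $X$ of level $j<p$,*

$$\overline{X^2}-\overline X^{\,2}\le\eta\,\overline{\Gamma(X)}\tag{5}$$

*up to an error that tends to zero in probability.*

We may approximate all the smooth functions in $C^1$ by polynomials. In the rest of this section, block functions are therefore real polynomials.

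### Displacements in time

Put $h=H/v$ and measure imaginary time $y$ with $h$, so that its period is $v\beta$. An *insertion* $\Pi$ is a sum or integral of monomials in the $n_z^a(y)$. It is evaluated in time order, with symmetrization at equal times. Other orderings at equal times differ by $O(1/s)$.

Let $\|\Pi\|$ be the total absolute weight of the coefficients. Hölder's inequality for traces gives $|\langle\Pi\rangle|\le\|\Pi\|$. An insertion is *bounded* if its degree and norm stay bounded as $s\to\infty$. A bounded equal-time insertion is *$r$-spread* if the monomials containing any given site have total weight $O(1/r)$.

**Lemma 1.** *If $X$ is real and $r$-spread, $\Pi$ is bounded and $|y-y'|=o(sr)$, then $\langle\Pi\,[X(y)-X(y')]\rangle\to0$.*

*Proof.* Each commutator costs a factor $1/s$, so $\|[X,[X,h]]\|=O(1/sr)$. For real $\lambda$, the Hermitian part of $e^{\lambda X}he^{-\lambda X}$ is therefore at least $h-C_\lambda/sr$. In every Schatten norm one has $\|e^B\|\le\|e^{{\rm Re}B}\|$ [11]. Hence

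$$\|e^{\lambda X}e^{-yh}e^{-\lambda X}\|\le e^{C_\lambda y/sr}\,\|e^{-yh}\|.$$

An imaginary part of $\lambda$ only conjugates by a unitary. Cauchy's estimate on a large fixed circle now gives $\|[X,e^{-yh}]\|=o(1)\|e^{-yh}\|$ for $y=o(sr)$. Moving $X$ past a factor of $\Pi$ costs $O(1/s)$, and Hölder's inequality completes the proof. ∎

### Displacements in space

We use Suzuki's transfer operator along the chains [12], in continuous time as in Ref. [2]. Let $\mathcal M_n(\zeta_1,\dots,\zeta_n)$ be the time-ordered trace of $n$ spin operators in one transverse plane, evolving with that plane's own Hamiltonian. A label $\zeta$ consists of a time in $[0,\beta]$, a site of the plane and a spin component. On the bosonic Fock space over these labels, define the kernel

$$K_{mn}=\frac{i^{m+n}\mathcal M_{m+n}}{\sqrt{m!\,n!}}.$$

It is symmetric, Hilbert–Schmidt, and real by time reversal. Expanding in the bonds along the chains shows that a ring of $N$ planes has partition function ${\rm Tr}\,K^N$. We rescale $K$ to have norm 1.

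Let $K[F]$ be the same kernel with a function $F$ of the $\sigma(y)$ inserted on our chain, and put $F^-(\sigma)=F(-\sigma)$. For real $F$ one has $K[F]^\dagger=K[F^-]$. The trace of $(K[F]^\dagger K[F])^n$ is a correlation function on a ring, so it is at most $\|F\|^{2n}{\rm Tr}\,K^{2n}$. Letting $n\to\infty$ gives

$$\|K[F]\|\le\|F\|.\tag{6}$$

This bound survives an additional factor $e^{i\lambda\hat\sigma}$, where $\lambda$ is real and $\hat\sigma$ is a time average of one component. Such a factor only adds an anti-Hermitian term to $h$.

Correlations on the infinite chain are expectations of products of these operators, over an even number of planes, in a unit vector $\Omega$. This vector purifies the normalized projection onto the eigenvalues $\pm1$ of $K$. Time translations $U_y$ are unitary and commute with $K$, and $K^2\Omega=U_y\Omega=\Omega$.

Let $A^a(y)$ be $-i/s$ times the annihilation operator with time $y/v$ and component $a$ on our chain. Then $[A^a(y),A^b(y')^\dagger]=(2/s)\delta_{ab}\delta(y-y')$. For a real function $F$ of time averages of $\sigma$, the kernel gives

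$$K[FF']=F(A)K[F']=K[F']F^-(A^\dagger).\tag{7}$$

For polynomial $F$, normal ordering gives

$$\|F(A^\dagger)\xi\|^2=\sum_{n\ge0}\frac{(2/s)^n}{n!}\int d^ny\,\|F^{(n)}_{y_1\dots y_n}(A)\xi\|^2,\tag{8}$$

where $F^{(n)}$ is the functional derivative and components are summed. There are no domain problems, since the $n$-particle components of vectors in the range of $K[F]$ decay like $C^n/\sqrt{n!}$.

**Lemma 2.** *For bounded $\Pi$, $\langle\Pi\,[n^a_z(y)-n^a_{z+1}(y)]\rangle\to0$.*

*Proof.* By Lemma 1 we may average both spins over a unit time interval. We may also take $\Pi$ to be a monomial. Insert $\exp\lambda(\hat\sigma_z+\hat\sigma_{z+1})$ with $\lambda=\lambda_1+i\lambda_2$. By (7) the two planes contribute

$$K[F_1e^{i\lambda_2\hat\sigma}]\;e^{-\lambda_1\hat A^\dagger}e^{\lambda_1\hat A}\;K[F_2e^{i\lambda_2\hat\sigma}].$$

The middle product is $e^{\lambda_1^2/s}$ times a unitary. Cauchy's estimate on $|\lambda|=\sqrt s$ bounds the derivative at $\lambda=0$ by $O(s^{-1/2})$. ∎

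We next derive the spatial analogue of the $f$-sum rule. Let $F$ be a bounded real polynomial in averages of $\sigma$ over time intervals of length 2. Call it $r$-spread if the monomials involving any given unit time interval have weight $O(1/r)$. For such an $F$ and a bounded vector $u$, put

$$w=F^-(A^\dagger)Ku,\qquad w'=F(A^\dagger)K^2u.$$

By (7), $Kw=K[F]Ku$ and $Kw'=K[F^-]K^2u$. Computing $\|w\|^2$ and $\|w'\|^2$ from (8), we obtain

$$\langle w,(1-K^2)w\rangle+\langle w',(1-K^2)w'\rangle=\mathcal D(F^-,u)+\mathcal D(F,Ku)+O(\|(1-K^2)u\|),\tag{9}$$

where $\mathcal D$ collects the terms $n\ge1$:

$$\mathcal D(F,u)=\frac2s\int dy\,\|K[F^{(1)}_y]u\|^2+O\Big(\frac1{s^2r}\Big)=O\Big(\frac1{sr}\Big).\tag{10}$$

The estimates hold because $\|F^{(n)}_{y_1\dots y_n}\|$ is $O(1/r)$ and has bounded integral. Both terms on the left of (9) are nonnegative.

### Exchanging space and time

A block function $X$ of level $j$ can be laid along either axis. We write $X(z,y)$ when its arguments are $n_{z+2i}(y)$, with $0\le i<L_j/2$. We write $\tilde X(z,y)$ when they are the averages of $n_z$ over $[y+2i,y+2i+2]$. Both versions are $L_j$-spread.

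**Lemma 3.** *Let $X_1,\dots,X_q$ have level $j$, and let $L_j\le D=o(sL_j)$. Let all coordinates below be at most $D$ in modulus, with $z_i,z_i'$ even. If $\Pi$ is bounded and supported in $|z|\ge D'$, where $D'/D\to\infty$, then*

$$\Big\langle\Pi\prod_iX_i(z_i,y_i)\Big\rangle-\Big\langle\Pi\prod_i\tilde X_i(z'_i,y'_i)\Big\rangle\to0.$$

*Of the assumptions on the ratios of lengths, only $L_{i+1}/L_i\to\infty$ is needed.*

*Proof.* We first show that $L_j$-spread one-site polynomials, placed on even sites $|z|=O(D)$, can all be moved to one site.

Call a bounded sequence of vectors *slow* if, up to $o(1)$ in norm, it lies in a spectral subspace $1-K^2\le o(1/D)$. On slow vectors, $K^{2k}$ acts as the identity up to $o(1)$ for $k=O(D)$. The two vectors that represent $\Pi$, to the left and to the right, are slow, since each carries a factor $K^{2k}$ with $k/D\to\infty$.

By (9) and (10), $K[F]K$ maps slow vectors to slow vectors. We can therefore delete the even powers of $K$ between the insertions. Neighbouring insertions then merge. Indeed, for slow $u$,

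$$K\,K[F]K\,K[F']Ku=KF(A)\,K^2\,K[F']Ku=K\,K[FF']Ku+o(1),$$

because $KF(A)$ is bounded by (6) and (8). This proves the claim.

The lemma now follows by induction on $j$. For $j=0$, Lemma 1 replaces each spin by the required time average, and the claim applies.

For $j>0$ we may assume, by linearity, that each $X_i$ is a single average $\overline{Y_i}$. By Lemma 1, move it to a time chosen uniformly from $y_i'+kL_{j-1}$, $0\le k<L_j/L_{j-1}$, independently for each $i$. The product becomes an average of products of the $Y_i$, placed at independent points of squares of side $L_j$.

Except for a fraction $o(1)$ of the choices, these points are at least $\sqrt{L_jL_{j-1}}$ apart in space. The induction hypothesis changes each $Y_i$ into $\tilde Y_i$. Averaging over the times then produces $\tilde X_i$ at time $y_i'$ on a random even site, and the claim applies again. ∎

In particular, for $X$ of level $j$,

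$$\mathbb E\,[X(z)-X(0)]^2\to0\qquad\text{for even }z=o(sL_j).\tag{11}$$

### Reduction to a spectral measure

Write $\ell=L_j$ and $L=L_{j+1}$. It suffices to show, for every polynomial block function $G$ of level $j+1$, that

$$\mathbb E\big[G^4(\overline{X^2}-\overline X^{\,2})\big]\le\eta\gamma+o(1),\qquad\gamma=\mathbb E\big[G^4\,\overline{\Gamma(X)}\big].\tag{12}$$

Indeed, let $Y$ be the left side of (5) minus the right side. Taking for $G$ polynomials in $Y$ that approximate $Y_+^{1/4}$ gives $\mathbb EY_+^2\to0$.

Let $\hat G$ be the average of $G(z,y)$ over even $z\in[L,2L)$ and $y\in[L,2L]$. Let $\theta$ and $\theta'$ be the reflections $y\to-y$ and $z\to1-z$. We use the weight

$$W=\hat G\cdot\theta\hat G\cdot\theta'\hat G\cdot\theta\theta'\hat G.$$

Shifting any factor by $(z,y)$, with $z$ even, changes $W$ by $O((|z|+|y|)/L)$ in norm.

Block functions are symmetric under reversal of their arguments. Lemmas 1 and 2 and Eq. (11) therefore give, for bounded equal-time $P$,

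$$\langle WP\rangle=\mathbb E[G^4P]+o(1).\tag{13}$$

By (11) and translation invariance, the right side is unchanged up to $o(1)$ if $P$ is translated by an even distance $O(L)$.

For this step and the sum rule in time, we use a finite ring. We take it so long that the correlations involved differ from their limits by $O(1/L)$.

To an insertion $P$ supported in $0\le y\le v\beta/2$, associate the time-ordered product of $P$ and $e^{-\beta H/2}/\sqrt Z$. This is a Hilbert–Schmidt operator of norm at most $\|P\|$. Reflection by $\theta$ gives the Hilbert–Schmidt inner product, and time translation acts as $e^{-y\mathcal L}$ with $\mathcal L=[h,\cdot\,]$.

Let $u_+$ be the operator associated with $\hat G\cdot\theta'\hat G$. Then $\|\mathcal Lu_+\|=O(1/L)$. Let $\nu$ be the joint spectral measure of momentum $k\in[-\pi/2,\pi/2]$ and of $\mathcal L$ in the vector $X(0,0)u_+$. For even $z$ and $0<y\le L$,

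$$C(z,y):=\langle W\,X(0,0)X(z,y)\rangle=\int e^{ikz-\omega y}\,d\nu(k,\omega)+O\Big(\frac{|z|+y}L\Big).\tag{14}$$

The integral is bounded at $z=0$, $y=L$. By convexity, replacing negative $\omega$ by 0 therefore costs only $O(y/L)$. We do so from now on.

Let $M$ be a power of two of order $s^{1/20}$, and fix $\epsilon>0$. Write $\sum'$ for the sum over even $r\in[M^2\ell,L/M^2]$ with weight $2/r$. Then $\sum'1=\pi s(\eta+o(1))$. Let $X_r$ be the average of $X(z,0)$ over even $z\in[0,r)$. Its form factor is

$$f_r(k)=\left[\frac{\sin(kr/2)}{(r/2)\sin k}\right]^2.$$

### The sum rule in time

The function $\langle X_ru_+,e^{-y\mathcal L}X_ru_+\rangle$ is convex in $y$, and minus its slope at $y=0$ is

$$\frac1{4s}\big\langle W\,[X_r,[H,X_r]]\big\rangle+O(1/L).$$

Since $X_r$ is $r$-spread, $r$ times the double commutator is a bounded insertion. Transverse bonds contribute $O(R)$ to it. Replacing commutators by Poisson brackets changes it by $O(1/s)$.

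The classical double commutator is the second derivative of $\frac12s^2\sum_z|n_z-n_{z+1}|^2$ along the flow generated by $X_r$. Only the even spins move, so it equals

$$s^2\sum_{z\ {\rm even}}\left[2|\dot n_z|^2+(2n_z-n_{z-1}-n_{z+1})\cdot\ddot n_z\right].$$

Here $|\dot n_z|\le|\nabla_zX_r|/s$ and $\sum_z\sup|\ddot n_z|=O(1/s^2r)$. By Lemma 2 and (13), the second term contributes $o(1/r)$.

By the Cauchy–Schwarz inequality, $\sum_z|\nabla_zX_r|^2$ is at most $2/r$ times the average of $\Gamma(X)$ over the translates in $X_r$. The first term thus contributes at most $4(\gamma+o(1))/r$. Consequently

$$\int f_r(k)(1-e^{-\omega y})\,d\nu\le(\gamma+o(1))\frac y{sr}+O\Big(\frac{r+y}L\Big).$$

Putting $y=\epsilon r$ and summing, we find

$${\sum}'\int f_r(k)(1-e^{-\epsilon\omega r})\,d\nu\le\pi\epsilon\eta\gamma+o(1).\tag{15}$$

### The sum rule in space

Define

$$\psi(x)=\int_0^12(1-t)e^{-xt}dt,\qquad I_r=\int(f_r-f_{2r})\,\psi(\omega r/\epsilon)\,d\nu.$$

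By (14), $I_r$ is a difference of two averages of ${\rm Re}\,C(z,y)$, up to $O(r/L)$. In the first, $z$ is the distance between two random even sites of $[0,r)$; in the second, of $[0,2r)$. In both, $y$ is the distance between two random points of $[0,r/\epsilon]$.

Put $z_0=M\ell$. Let $\xi$ be the vector obtained by applying the planes $z\ge1$ to $\Omega$, with the insertion $X(z_0,0)\,\hat G\cdot\theta\hat G$. Define $\xi'$ likewise, with $\theta'X(-z_0,0)$ in place of $X(z_0,0)$. For even $z\ge2z_0$,

$$C(z,y)=\langle\xi',K^{z-2z_0}U_y\xi\rangle+O((z+|y|)/L).$$

Write $K^2=e^{-2\mu}$, and let $B_r$ be the average of $U_y$ over $[0,r/\epsilon]$. Since $C(z,-y)=C(z,y)^*$, we obtain

$$I_r={\rm Re}\langle\xi',Q_r\xi\rangle+O\Big(\frac{z_0}r+\frac rL\Big),\qquad Q_r=[\psi(r\mu)-\psi(2r\mu)]B_r^\dagger B_r.$$

The errors sum to $o(1)$ under $\sum'$. Also $0\le\psi(x)-\psi(2x)\le C\min(x,1/x)$, so the operator $\sum'Q_r$ is bounded uniformly in $s$. We may therefore replace $\xi$ and $\xi'$ by any vectors within $o(1)$ of them.

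Let $u$ be the vector built from $\hat G\cdot\theta\hat G$ and the planes $z\ge z_0+2$. It satisfies $\|(1-K^2)u\|=O(1/L)$ and $\|(U_y-1)u\|=O(|y|/L)$. Both $\xi$ and $\xi'$ are within $o(1)$ of each of

$$\xi_0=K^{z_0-1}K[\tilde X]Ku,\qquad\xi_1=K^{z_0}K[\tilde X^-]K^2u.$$

To see this, expand the squared distances. Each term is a correlation of $W$ with two copies of $X$ or $\tilde X$, of size $\ell$ and at distance about $2M\ell$. Lemmas 2 and 3 convert these copies one at a time.

Let $F$ be the average of $\tilde X$ over time shifts in $[0,r/\epsilon]$, and define $w,w'$ as in (9). Up to $O(r/L)$, we have $B_r\xi_0=K^{z_0}w$ and $B_r\xi_1=K^{z_0+1}w'$. Using $\psi(x)-\psi(2x)\le x/3$ and $2\mu K^2\le1-K^2$, Eq. (9) gives

$$\langle\xi_0,Q_r\xi_0\rangle+\langle\xi_1,Q_r\xi_1\rangle\le\frac r6\left[\mathcal D(F^-,u)+\mathcal D(F,Ku)\right]+O(r/L).$$

It remains to evaluate $\mathcal D(F^-,u)$; the other term is treated in the same way. At a given time, only shifts in an interval of length $\ell$ contribute to $F^{(1)}$. By the Cauchy–Schwarz inequality, the integral in (10) is at most $\epsilon/r$ times the average over shifts of

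$$\frac\ell2\sum_i\big\|K[(\nabla_i\tilde X)^-]u\big\|^2.$$

Up to $o(1)$, this is the correlation of $W$ with $\frac\ell2\sum_i\nabla_i\tilde X\cdot\nabla_i\tilde X$, the two factors lying on adjacent sites. Lemma 2 puts them on the same site, and Lemma 3 turns the result into the equal-time function $\Gamma(X)$. By (13) its value is $\gamma+o(1)$.

Each $\mathcal D$ is thus at most $2\epsilon(\gamma+o(1))/sr$. Since $f_{2r}=f_r\cos^2(kr/2)$, we conclude that

$${\sum}'\int f_r(k)\sin^2(kr/2)\,\psi(\omega r/\epsilon)\,d\nu\le\frac{\pi\epsilon\eta\gamma}3+o(1).\tag{16}$$

### Combining the two sum rules

Add (15) to three times (16) and divide by $\pi\epsilon$. The result is $\int\Phi\,d\nu\le2\eta\gamma+o(1)$, with $\Phi\ge0$.

Consider the window $M^3/L\le|k|\le1/M^3\ell$, and put $x=\omega/|k|$ and $t=|k|r/2$. In this window $\sum'$ is a Riemann sum for $\int dt/t$, with vanishing mesh and a range that exhausts $(0,\infty)$. Also $f_r\ge(\sin t/t)^2$. As $s\to\infty$, the two parts of $\Phi$ are therefore bounded below by

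$$\frac1{\pi\epsilon}\int_0^\infty\frac{\sin^2t}{t^3}(1-e^{-2\epsilon tx})\,dt\qquad\text{and}\qquad\frac3{\pi\epsilon}\int_0^\infty\frac{\sin^4t}{t^3}\,\psi(2tx/\epsilon)\,dt.$$

As $\epsilon\to0$ these tend to $x$ and $1/x$. Here we use $\psi(x)\sim2/x$ and the integrals $\pi/2$ and $\pi/3$ of $(\sin t/t)^2$ and $(\sin t/t)^4$.

The first part of $\Phi$ increases with $x$ and the second decreases, so uniformity is needed only for $1/3\le x\le3$, where it is clear. Since $x+1/x\ge2$, letting $s\to\infty$ and then $\epsilon\to0$ gives

$$\nu\left(M^3/L\le|k|\le1/M^3\ell\right)\le\eta\gamma+o(1).\tag{17}$$

Finally, put $r_0=M^4\ell$ and $r_1=L/M^4$. By (11), $\int(1-f_{r_0})\,d\nu\to0$. Hence $\nu$ has vanishing mass above the window.

Apply (11) to $X$, and then with $r_1$ in place of $L_{j+1}$. This gives $\mathbb E(X_{r_1}-\overline X)^2\to0$. The left side of (12) is therefore $\int(1-f_{r_1})\,d\nu+o(1)$. Below the window, $1-f_{r_1}=O(M^{-2})$. Thus (17) implies (12), and the Proposition is proved. ∎

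## III. DERIVATION OF THE BOUND ON THE CRITICAL RATIO

The main step is the following statement. For $\alpha<1$ there are $p$ and $c>0$, depending only on $\alpha$, such that under the hypotheses of Sec. II with $p\eta\le\alpha$,

$$\liminf_{s\to\infty}\big\langle(\bar n^3)^2\big\rangle\ge c.\tag{18}$$

Here $\bar n^3$ is the average of the third component over the even sites of a block of length $L_p$. We prove (18) first, and then deduce the Theorem.

### The one-loop flow

Let $\mathcal N(x)=\varphi(|x|^2)x$ be smooth on $\mathbb R^3$ and equal to $x/|x|$ for $|x|\ge1/2$. Define the block spins

$$b_0=\mathcal N(n),\qquad b_{j+1}=\mathcal N(\overline{b_j}).$$

We claim that, up to errors vanishing in probability,

$$|b_j|=1,\qquad\Gamma(e\cdot b_j)\le g_j\,|e\times b_j|^2\quad\text{for all unit vectors }e,\tag{19}$$

as long as $\eta g_i\le1/4$ for $i<j$. Here $g_0=1$ and

$$g_{j+1}=g_j\left[1+\frac{\eta g_j(1+\eta g_j)}{1-2\eta g_j}\right].\tag{20}$$

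The case $j=0$ is immediate. Assume (19) at level $j$. Its errors are bounded, so by translation invariance they remain negligible after averaging over sub-blocks. We omit them below.

Apply (5) to $X=e\cdot b_j$. Both sides are bounded quadratic forms in $e$. The inequality therefore holds for all unit $e$ simultaneously, and $e$ may depend on the configuration. Summing over a basis gives $1-\rho^2\le2\eta g_j$, where $\rho=|\overline{b_j}|$. Thus $\rho>1/2$ and $b_{j+1}=\overline{b_j}/\rho$.

Take an orthonormal frame $e,e',b_{j+1}$. Let $V,V',V''$ be the variances of the corresponding components of $b_j$ over the sub-blocks, so that $V+V'+V''=1-\rho^2$. Equations (5) and (19) give

$$V\le\eta g_j,\qquad V'\le\eta g_j(1-V'),\qquad V''\le\eta g_j(V+V').$$

Hence $V'+V''\le\eta g_j(1+\eta g_j)$. The gradient of $b_{j+1}$ has no component along $b_{j+1}$. Along $e$ the chain rule gives

$$\Gamma(e\cdot b_{j+1})=\frac{\overline{\Gamma(e\cdot b_j)}}{\rho^2}\le g_j\frac{1-V}{\rho^2}=g_j\left[1+\frac{V'+V''}{\rho^2}\right]\le g_{j+1}.$$

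This proves (19). Note that the fluctuation $V$ along $e$ has cancelled, leaving only one of the two transverse directions at first order in $\eta$.

Equation (20) reads $1/g_{j+1}=1/g_j-\eta+O(\eta^2g_j)$. If $p$ is large, depending only on $\alpha$, and $p\eta\le\alpha$, then $g_j\le2/(1-\alpha)$ and $\eta g_j\le1/4$ for all $j\le p$. Therefore $|b_p|\to1$ in probability.

### From block spins to the magnetization

Replace $\varphi$ by a polynomial, so that $b_p$ changes uniformly by at most $1/2$. Let $P$ be the third component of the resulting polynomial. Its degree and norm are bounded in terms of $\alpha$ only. By rotation invariance, $\liminf\langle P^2\rangle\ge1/12$.

We compare $\langle P^2\rangle$ with the two-point function, using the loop representation of bipartite antiferromagnets [13]. Write each spin as $2s$ symmetrized spins $1/2$, so that $(-1)^zn_z$ is an average of Pauli matrices $\tau$. There is then a probability measure on loops with two properties:

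- Given the loops, a product of Pauli matrices contributes, up to a phase, the product over loops of the normalized traces of the matrices met along each loop.
- The staggered correlation of two matrices $\tau^3$ is the probability that they lie on the same loop.

Now $P$ changes sign under the rotation by $\pi$ about the first axis. Each of its monomials therefore contains an odd total number of matrices $\tau^2$ and $\tau^3$. Consider a product of two such monomials. If no loop meets both, some loop carries an odd number of these matrices, and its trace vanishes.

In the nested averages defining $P^2$, each factor sits on a uniformly chosen even site of the block, and the choices for the two monomials are independent. A union bound over pairs of factors gives

$$\langle P^2\rangle\le C_\alpha\big\langle(\bar n^3)^2\big\rangle+O(1/s).$$

This proves (18).

### Long-range order

Let $\mathcal S(d{\bf k})$ be the spectral measure of the staggered correlation of $S^3$ in the infinite-volume state. It has an atom $m^2/3$ at ${\bf k}=0$. The infrared bound [6] states that away from the origin it has a density at most

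$$C\left[\frac T{\mathcal E_{\bf k}}+\frac s{\sqrt{\mathcal E_{\bf k}}}\right],\qquad\mathcal E_{\bf k}=1-\cos k_1+R\sum_{i>1}(1-\cos k_i),\tag{21}$$

with a universal constant $C$. In a ground state the first term is absent. On the cubic lattice its integral is $O(T/\sqrt R)=O(\kappa s^2)$.

Suppose the Theorem fails, for a small $\kappa$ to be fixed below, along a sequence $s\to\infty$. Passing to a subsequence, let $\ln(1/R)/2\pi s\to t\in[0,\alpha]$.

If $t=0$, the second term of (21) integrates to $O(s+s\ln(1/R))=o(s^2)$. Since $\mathcal S$ has total mass $s(s+1)/3$, we obtain $m^2\ge(1-C\kappa-o(1))s^2$.

If $t>0$, then $R\to0$. Let $L_p$ be the largest power of two not exceeding $1/(50\kappa s\sqrt R)$. For $T\le\kappa s^2\sqrt R$ we can choose the intermediate lengths so that (3) holds with $\eta=t/p$. The bound (18) holds along arbitrary sequences of cross-sections and of such temperatures, so it passes to the limiting states:

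$$\int f_{L_p}(k_1)\,\mathcal S(d{\bf k})\ge(c-o(1))s^2.$$

We have $f_{L_p}\le1$ and $\int f_{L_p}\,dk_1=O(1/L_p)$. On either lattice, the region $|k_1|\le\sqrt R$ contributes $O(s)$ to the second term of (21). In the remaining region $\mathcal E_{\bf k}^{-1/2}=O(R^{-1/2})$, so it contributes $O(s/L_p\sqrt R)=O(\kappa s^2)$. Hence

$$m^2/3\ge(c-C\kappa-o(1))s^2.$$

Neither $c$ nor $C$ depends on $\kappa$. For $\kappa$ small, both cases contradict $m^2<\kappa s^2$. This proves the Theorem. ∎

## IV. DISCUSSION

We first compare with the direct use of the infrared bound. With the constants of Ref. [6], and for $\sqrt R\ll|k_1|\ll1$, it bounds each component of the ground-state structure factor by about $\sqrt{2/3}\,s/|k_1|$. The three components then account for at most $\sqrt6\,s\ln(1/R)/2\pi$ of the sum rule $s(s+1)$, to leading order. This is the origin of the exponent $2\pi/\sqrt6$.

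In our proof the infrared bound handles only the lengths beyond $L_p$. The shorter lengths are controlled by (20), whose limit for small $\eta$ is

$$\frac1{g(L)}=1-\frac{\ln L}{\pi s}.$$

This is the one-loop flow of the $O(3)$ $\sigma$-model with bare coupling $2/s$. It becomes singular at Haldane's length $e^{\pi s}$. The Theorem says that the chains order when the crossover length $R^{-1/2}$ is exponentially shorter than that length.

The result also constrains the cut-off in Eq. (2). That formula can describe the Heisenberg model at large $s$ only if $8\pi^2/3(a\Lambda)^2\ge2\pi$, that is, $a\Lambda\le\sqrt{4\pi/3}\approx2.05$. The value $2.1$, fitted at $s=1$, gives the exponent $5.97$. At large $s$ it would overestimate $R_c$ by an exponentially large factor.

The temperature scale in the Theorem is the correct one for order of size $s$. On the cubic lattice, the Mermin–Wagner argument [14] gives $m^2\le Cs^4\sqrt R/T$. Thus $m/s$ is small when $T\gg s^2\sqrt R$.

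For integer $s$ the exponent $2\pi$ is expected to be optimal. Chain mean-field theory [15] makes $R_c$ proportional to the square of the Haldane gap up to powers of $s$, in agreement with Ref. [3]. A proof would require control of the gapped phase at large $s$, which the present method does not provide. Our constants $\kappa$ and $s_0$ are not explicit, and the Theorem gives no numerical information for $s=1$.
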